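# Proportional division of chores and cake with a linear number of queries

Claude

*Autonomous unpublished manuscript*

## Abstract

Farhadi and Hajiaghayi proved that deterministic proportional chore division among $n$ agents needs $\Omega(n\log n)$ Robertson–Webb queries, matching the Even–Paz protocol. We show that the zero-error randomized complexity is $\Theta(n)$. Our protocol always returns an exactly proportional allocation and makes $O(n)$ queries in expectation. It works for both chores and cake.

We also extend the deterministic lower bound to every approximation factor. For $1\le\alpha\le n/2$, guaranteeing each agent a cost of at most $\alpha/n$ has deterministic complexity $\Theta((n/\alpha)\log(n/\alpha))$ and zero-error randomized complexity $\Theta(n/\alpha)$.

## 1. Introduction

### The model

Each of $n$ agents has a nonatomic Borel probability measure $v_i$ on $[0,1]$. A protocol may make two kinds of queries [12], and we count both.

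- $\mathrm{Eval}_i(x,y)$ returns $v_i([x,y])$.
- $\mathrm{Cut}_i(x,r)$ returns the leftmost $y\ge x$ with $v_i([x,y])=r$, or reports that there is none.

An *allocation* partitions $[0,1]$ into finitely many intervals and gives each interval to an agent. Its *size* is the number of intervals, and $X_i$ denotes the union of those given to agent $i$. It is *proportional* if every agent has $v_i(X_i)\le 1/n$ in the case of a chore, or $v_i(X_i)\ge 1/n$ in the case of a cake.

Protocols use exact real arithmetic, and randomized protocols may draw uniform real numbers. A *Las Vegas* protocol terminates with a correct output with probability one on every input.

### Previous results

Even and Paz [7] gave a deterministic proportional protocol with $O(n\log n)$ queries, which also works for chores. Matching deterministic lower bounds were proved by Woeginger and Sgall [13] for cake with connected pieces, by Edmonds and Pruhs [5] for cake in general, and by Farhadi and Hajiaghayi [8] for chores. The bound of [5] covers approximate fairness, whereas that of [8] is stated for exact proportionality.

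Linear bounds were known only for relaxed problems. Edmonds and Pruhs [6] gave a randomized $O(n)$-query cake protocol that is fair up to a constant factor. If evaluations are free, then $O(n)$ cut queries suffice. Even and Paz [7] achieved this with randomization and $O(n\log n)$ expected evaluations. Arndt, Im, Moseley and Pruhs [1] recently achieved it deterministically with $O(n^2)$ evaluations.

Randomized $\Omega(n\log n)$ lower bounds were known in two restricted cake models: when cuts have finite precision [5], and when every agent must receive a single interval (Arndt, Pruhs and Tran [2]). To my knowledge, no protocol with $o(n\log n)$ queries was known for exact proportionality in the unrestricted model, for either chores or cake.

### New results

**Theorem 1.** For both chores and cake, there is a Las Vegas protocol that finds a proportional allocation of size $O(n)$ with $O(n)$ expected queries.

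More generally, let $t_1,\dots,t_n$ be positive real entitlements with sum $1$. Then $O(1/\min_i t_i)$ expected queries suffice to guarantee $v_i(X_i)\le t_i$ for all $i$ (chores), or $v_i(X_i)\ge t_i$ for all $i$ (cake).

The protocol uses exact queries and disconnected pieces, so it does not conflict with [2] or [5]. It shows that the restrictions in those lower bounds are necessary. It also handles irrational entitlements, for which no deterministic cake protocol has a bounded number of queries [3]; see [4] for rational entitlements.

Our second theorem contains the main theorem of [8] as the case $m=n$.

**Theorem 2.** Let $m>1$ be real. For any number of agents, a deterministic chore protocol that guarantees $v_i(X_i)\le 1/m$ for all $i$ makes at least $\frac18 m\ln m$ queries in the worst case. If $m>3$ and all densities are promised to be at least $1/2$, it still needs $\frac1{40}m\ln(m/3)$ queries.

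**Corollary 3.** Let $1\le\alpha\le n/2$ and $m=n/\alpha$. Dividing a chore so that every agent has cost at most $\alpha/n$ has deterministic query complexity $\Theta(m\log m)$ and Las Vegas query complexity $\Theta(m)$. Proportional cake cutting has Las Vegas query complexity $\Theta(n)$.

All implied constants are absolute. Those in Theorem 1 are very large, and I have not optimized them.

### Overview

We first show how to realize any convex combination of two allocations with only a fivefold increase in size (Section 2). It then suffices to divide the *whole* resource fairly among *some* constant fraction of the agents (Section 3). We repeat that step a constant number of times, recurse on the few remaining agents, and combine the results (Section 4).

For the main step, we cut the resource into $\Theta(n)$ random cells. Nine random agents set a benchmark value for each cell, and it is cheap to find agents who accept part of a cell at its benchmark. The benchmarks may miss the correct total by some amount $\Delta$. But then the nine agents disagree, and by symmetry so do many other pairs of agents. One random bid per agent turns this disagreement into a gain of at least $\Delta$, however small $\Delta$ is.

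Cut points drawn from the average measure, random circular cuts and exchangeability arguments also appear in recent randomized envy-free protocols [9, 10]. The proof of Theorem 2 follows [5, 8] in using a separate adversary for each agent. It replaces their value trees with a continuous distortion whose strength decreases over time.

## 2. Mixing allocations

Put $\sigma=1$ for cake and $\sigma=-1$ for chores. Write $a\succeq b$ for $\sigma a\ge\sigma b$, and $a^+$ for $\max(a,0)$. For a nonzero, nonnegative vector $c$, let $|c|=\sum_i c_i$. An allocation of an interval $J$ is **$c$-fair** if
$$v_i(X_i)\succeq \frac{c_i}{|c|}\,v_i(J)\qquad\text{for every } i.$$
We sometimes replace an agent by *clones* that have its valuation and share its weight. The agent receives the union of their pieces, which preserves fairness.

**Lemma 4 (two agents).** Let $0<\theta<1$ and $\tau=\min(\theta,1-\theta)$. With $O(1/\tau)$ expected queries, one can find a $(\theta,1-\theta)$-fair allocation of an interval $J$ of size at most $5$.

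*Proof.* If an agent values $J$ at zero, give $J$ to that agent (chores) or to the other agent (cake). Otherwise normalize so that $v_1(J)=v_2(J)=1$.

For $t\in[0,1)$, let $J_t$ be the shortest prefix of $J$ with $v_1(J_t)=t$, and let $J_1=J$. Identify $[s,t)$ with $J_t\setminus J_s$, and view $[0,1)$ as a circle. Length on the circle is then $v_1$-value. Define
$$G(t)=\sigma\,(v_2(J_t)-t).$$
One value of $G$ costs two queries, and $G(0)=G(1)=0$.

Call $\sigma(v_2(Y)-v_1(Y))$ the *excess* of a set $Y$. The arc from $s$ to $t$ has excess $G(t)-G(s)$, even if it wraps around. It suffices to give agent 1 a union of at most two arcs with total length $\theta$ and excess at most $0$.

Sample $k=\lceil 8/\tau\rceil$ independent uniform points. Among them, let $a$ maximize $G$ and let $b$ minimize $G$. Put $D=G(a)-G(b)$. The arc $B$ from $a$ to $b$, which is empty if $a=b$, has excess $-D$. Let $\ell$ be its length.

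- If $\ell\le\theta$, add to $B$ an arc of length $\theta-\ell$, placed uniformly inside the complement of $B$. Each endpoint of the added arc is uniform on a set of length $1-\theta$.
- If $\ell>\theta$, remove from $B$ a uniformly placed subarc of length $\ell-\theta$. Each endpoint of the removed arc is uniform on a set of length $\theta$.

Let $Z=\{t: G(t)\notin[G(b),G(a)]\}$. If both new endpoints avoid $Z$, the excess changes by at most $D$, so it is still at most $0$.

A further uniform point lies in $Z$ only if it gives the strict maximum or the strict minimum of $k+1$ independent, identically distributed values. So the expected measure of $Z$ is at most $2/(k+1)$. The trial therefore fails with probability at most $4/((k+1)\tau)\le 1/2$. We compute the excess and repeat the trial until it succeeds. The final set has at most four endpoints, so $J$ is divided into at most five intervals. ∎

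**Lemma 5 (mixing).** Suppose we have a $c$-fair allocation of $J$ of size $S$ and a $c'$-fair allocation of $J$ of size $S'$. Let $\theta=|c|/(|c|+|c'|)$. One can find a $(c+c')$-fair allocation of size at most $5(S+S')$ with $O\big((S+S')/\min(\theta,1-\theta)\big)$ expected queries.

*Proof.* Call the allocations $X$ and $X'$. Their common refinement has at most $S+S'$ intervals. Using Lemma 4, divide each interval between its $X$-owner, with share $\theta$, and its $X'$-owner, with share $1-\theta$. The value received by agent $i$ is then
$$\succeq\ \theta v_i(X_i)+(1-\theta)v_i(X'_i)\ \succeq\ \frac{c_i+c_i'}{|c|+|c'|}\,v_i(J).\qquad∎$$

The recursion in Section 4 relies on the factor $5$ being independent of $\theta$.

**Lemma 6 (a slow protocol).** Suppose some agents have shares $f_i\ge\delta>0$ with sum $1$. One can find an $f$-fair allocation of $J$ of size $O(\delta^{-4})$ with $O(\delta^{-4})$ expected queries.

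*Proof.* Split agent $i$ into $\lfloor f_i/\delta\rfloor$ equal clones. This gives at most $1/\delta$ clones, with weights in $[\delta,2\delta)$.

A single clone receives all of $J$. Otherwise, split the clones into two groups whose cardinalities differ by at most one. Recursively divide all of $J$ within each group, and mix the two allocations by Lemma 5. Each group has at least $1/5$ of the total weight. By induction, for at most $2^h$ clones the size is at most $10^h$ and the expected number of queries is $O(10^h)$. Since $\log_2 10<4$, the lemma follows. ∎

## 3. Serving a constant fraction of the agents

**Lemma 7.** There are absolute constants $n_0$ and $\beta>0$ with the following property. Given $n\ge n_0$ agents with weights $w_i\in[1,2]$, a Las Vegas protocol with $O(n)$ expected queries finds

- a set $U$ of at least $\beta n$ agents,
- a vector $c\ge0$ of *credits*, supported on $U$, and
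- a $c$-fair allocation of $[0,1]$ of size $O(n)$.

Moreover, each $i\in U$ is either **full**, meaning $c_i=w_i$, or **partial**, meaning $c_i\le w_i/2$. At most $|U|/40$ members of $U$ are partial.

The rest of this section proves the lemma. Set
$$\eta=10^{-7},\qquad M=10^{10},\qquad K=\lfloor n/L\rfloor,\qquad N=MK,$$
where $L=\max(2560M,\,1000C_1)$. The constant $C_1$ comes from Claim 9 and does not depend on $L$. We take $n_0\ge 2L$. Thus $K$ and $N$ are $\Theta(n)$, and $n\ge 2560N$.

### 3.1 One attempt

An attempt promises each of certain agents a fraction $f_i$ of one cell, together with a credit $c_i$. The cells are physically divided only after an attempt succeeds.

**Step 1: cells.** Draw $K-1$ independent points from the measure $\bar v=\frac1n\sum_i v_i$. One draw consists of asking a uniformly random agent for $\mathrm{Cut}(0,t)$, with $t$ uniform. The points divide $[0,1]$ into cells $I_1,\dots,I_K$. Write
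$$p_{ij}=N v_i(I_j),\qquad\text{so that}\qquad\sum_j p_{ij}=N.$$
The protocol will query only $O(n)$ of these numbers.

**Step 2: benchmarks.** Choose a *panel* of nine independent, uniformly random agents $a_1,\dots,a_9$, and have them evaluate every cell. Let $q_j$ be the median of their nine values $p_{a_kj}$. Define
$$\Delta=\sigma\Big(N-\sum_j q_j\Big),\qquad e_{ij}=\big(\sigma(p_{ij}-q_j)\big)^+.$$

**Step 3: bids.** Each agent independently becomes a *bidder* with probability $1/8$. A bidder $i$ chooses one cell and evaluates it. With probability $1/2$ the cell is uniformly random. Otherwise it is the cell containing a point drawn from $v_i$. Thus $i$ bids on cell $j$ with probability
$$\pi_{ij}=\frac{p_{ij}+M}{16N}.$$
The *amount* of this bid is
$$b_{ij}=\begin{cases}w_i/p_{ij}&\text{if }p_{ij}\ge w_i/\eta,\\ \eta/2&\text{otherwise.}\end{cases}$$
Since $w_i\ge1$ and $M\eta/2\ge1$, we have
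$$0<b_{ij}\le\eta,\qquad \pi_{ij}b_{ij}\ge\frac1{16N}.\tag{1}$$

Let $s_j$ be the number of bids on cell $j$, and put
$$\delta_j=\frac{\eta}{2+s_j+q_j}.$$
In cell $j$, consider the bids with $e_{ij}>0$ in decreasing order of $e_{ij}$. Accept them until their total amount is at least $1-3\eta$ or none remain. An accepted bidder gets
$$f_i=\max(b_{ij},\delta_j),\qquad c_i=b_{ij}p_{ij}.$$
This bidder is full in the first case of the definition of $b_{ij}$, and partial in the second. The fractions promised in cell $j$ sum to at most $1-2\eta+s_j\delta_j\le 1-\eta$.

**Step 4: filling the cells.** Process the cells in order, reading from a single sequence of $\lfloor n/8\rfloor$ independent, uniformly random agents. An agent $i$ read while cell $j$ is current is *recruited* if it is not a bidder, has not been read before, and has $p_{ij}\succeq q_j$.

Let $z$ denote the fraction of cell $j$ not yet promised.

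- While $zq_j\ge3$, the next recruit gets $f_i=w_i/q_j$.
- Once $zq_j<3$, the next six recruits share the remaining fraction equally. This completes the cell.

Every recruit gets credit $c_i=f_iq_j$. Recruits of the first kind are full, and the last six are partial.

**Step 5: test.** All other agents have credit zero. The attempt *succeeds* if

1. every cell is completed,
2. $|c|\succeq N$, and
3. $\sum_j\delta_j^{-4}\le C_2K$, where $C_2$ is the constant in Claim 9.

An attempt always makes $O(n)$ queries.

### 3.2 Accounting

**Claim 8.** Cell $j$ needs at most $q_j+6$ recruits and has at most $2/\eta+6$ partial agents. Every agent promised a fraction of cell $j$ satisfies $f_i\ge\delta_j/6$ and $f_ip_{ij}\succeq c_i$. If all cells are completed, then
$$\sigma(|c|-N)\ \ge\ (1-\eta)\sum_{(i,j)\text{ accepted}}b_{ij}e_{ij}\ -\ \Delta.\tag{2}$$

*Proof.* A full recruit takes a fraction of at least $1/q_j$, and a partial bidder takes $\eta/2$. This gives both counts. The fraction left for the last six recruits is at least $\eta$ if the cell has no full recruit, and at least $1/q_j$ otherwise. Hence all fractions are at least $\delta_j/6$.

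A recruit has $f_ip_{ij}\succeq f_iq_j=c_i$. For an accepted bidder we show that
$$f_ip_{ij}\succeq c_i,\qquad \sigma(c_i-f_iq_j)\ge(1-\eta)b_{ij}e_{ij}.\tag{3}$$
Both statements are immediate if $f_i=b_{ij}$. Suppose instead that $f_i=\delta_j>b_{ij}$. Since $\delta_j\le\eta/2$, the bidder is full, and
$$\delta_jq_j<\eta<w_i=b_{ij}p_{ij}<\delta_jp_{ij}.$$
So $p_{ij}>q_j$. As $e_{ij}>0$, this forces $\sigma=1$. Now $f_ip_{ij}\ge c_i$, and
$$c_i-f_iq_j\ge w_i-\eta\ge(1-\eta)b_{ij}p_{ij}\ge(1-\eta)b_{ij}e_{ij}.$$
This proves (3).

Finally, sum $\sigma(c_i-f_iq_j)$ over all accepted bidders and recruits. The fractions in each cell sum to $1$, so the total is $\sigma(|c|-\sum_jq_j)=\sigma(|c|-N)+\Delta$. Recruits contribute zero, so (3) gives (2). ∎

### 3.3 An attempt succeeds with probability at least one half

Let $A_j=\{i:p_{ij}\succeq q_j\}$ and $\rho_j=|A_j|/n$. The set $A_j$ contains a panel member, so $\rho_j>0$.

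**Claim 9 (moments).** There is a constant $C_1$, independent of $L$, such that with probability at least $0.9$,
$$\sum_j\big[(1+q_j)^4+\rho_j^{-2}\big]\le C_1K.\tag{4}$$
There is also a constant $C_2$ such that condition 3 of the test holds with probability at least $0.9$.

*Proof.* Let $\bar p_j=N\bar v(I_j)$. The numbers $\bar v(I_j)$ are distributed as the spacings of $K-1$ uniform points. Hence
$$\mathbb E\,\bar p_j^{\,4}=\frac{24N^4}{K(K+1)(K+2)(K+3)}\le24M^4.$$

Condition on the cells. If $q_j>t\bar p_j$, then five panel values exceed $t\bar p_j$. By Markov's inequality and independence, this has probability at most $\binom95t^{-5}$. So the conditional expectation of $q_j^4$ is $O(\bar p_j^{\,4})$.

Next, fix $x\in(0,1)$. Call $i$ *extreme* if at most $xn$ agents $i'$ have $p_{i'j}\succeq p_{ij}$. Applying the definition to an extreme agent with the smallest $\sigma p_{ij}$ shows that at most $xn$ agents are extreme. If $\rho_j\le x$, then five of the nine panel draws are extreme. Thus $\Pr[\rho_j\le x]\le\binom95x^5$, and $\mathbb E\rho_j^{-2}=O(1)$.

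None of these bounds involves $L$, so Markov's inequality gives (4) with $C_1$ independent of $L$.

Given the cells, $s_j$ is a sum of independent Bernoulli variables with mean $n(\bar p_j+M)/(16N)=O(1+\bar p_j)$. Its conditional fourth moment is therefore $O((1+\bar p_j)^4)$. It follows that $\mathbb E\,\delta_j^{-4}=O(1)$, and Markov's inequality gives $C_2$. ∎

**Claim 10 (filling).** Fix any cells and panel satisfying (4). Then all cells are completed with probability at least $0.9$.

*Proof.* Let $H_j$ be the number of bidders in $A_j$ plus the number of terms of the entire Step 4 sequence that lie in $A_j$. This is a sum of independent Bernoulli variables with mean at most $|A_j|/4$. By Chebyshev's inequality and (4),
$$\Pr\big[H_j\ge|A_j|/2\text{ for some }j\big]\le\sum_j\frac4{n\rho_j}\le\frac{4C_1K}{n}.$$

For the analysis, stop Step 4 early if at least half of some $A_j$ consists of bidders and agents already read. The display bounds the probability of this event. Until the process stops, each agent read for cell $j$ is recruited with conditional probability at least $\rho_j/2$. The expected number of agents read is therefore at most
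$$\sum_j\frac{2(q_j+6)}{\rho_j}\le6\sum_j\big[(1+q_j)^2+\rho_j^{-2}\big]\le6C_1K.$$
The sequence has at least $n/16$ terms, so the stopped process exhausts it with probability at most $96C_1K/n$. The total failure probability is at most $100C_1K/n\le100C_1/L\le0.1$. ∎

We now compare $\Delta$ with the disagreement among all the agents. Every row of $(p_{ij})$ has the same sum, so we may define
$$d(i,i')=\tfrac12\sum_j|p_{ij}-p_{i'j}|=\sum_j\big(\sigma(p_{ij}-p_{i'j})\big)^+.$$
Let $d^*$ be the $\lceil n^2/80\rceil$-th largest of these $n^2$ numbers. Call an ordered pair *far* if $d(i,i')\ge d^*$. At least $n^2/80$ pairs are far, and fewer than $n^2/80$ pairs have $d(i,i')>d^*$.

**Claim 11 (shortfall).** With probability at least $0.9$, we have $\Delta\le8d^*$.

*Proof.* Each $q_j$ is one of the panel's values, so
$$\Delta=\sum_j\sigma(p_{a_1j}-q_j)\le\sum_{k=2}^9d(a_1,a_k).$$
Given the cells, each $(a_1,a_k)$ is a uniformly random ordered pair. Each of the eight terms thus exceeds $d^*$ with probability less than $1/80$. ∎

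**Claim 12 (gain).** Fix any cells and panel with $\Delta\le8d^*$. Then, with probability at least $0.9$,
$$(1-\eta)\sum_{(i,j)\text{ accepted}}b_{ij}e_{ij}\ge\Delta.$$

*Proof.* We may assume $\Delta>0$. Put $\Gamma=9\Delta/8$ and $\lambda=1/36$. We construct a fractional assignment with gain at least $\Gamma$, and then show that the bids contain a good sample of it. Both objects are used only in the analysis.

*A fractional assignment.* For every far pair $(i,i')$,
$$\sum_j\max(e_{ij},e_{i'j})\ \ge\ \sum_j\big[\max(\sigma p_{ij},\sigma p_{i'j})-\sigma q_j\big]=\Delta+d(i,i')\ \ge\ \Gamma.$$
Let $\hat e_{ij}=\min(e_{ij},\Gamma)$. Then $\sum_j\max(\hat e_{ij},\hat e_{i'j})\ge\Gamma$ as well, because either some term equals $\Gamma$ or no term has changed.

Choose a uniformly random far pair. Give each cell $j$ to the member with the larger $\hat e_{ij}$, breaking ties in favor of the first member. Let $y_{ij}$ be the probability that $i$ gets cell $j$. Each agent belongs to at most $2n$ ordered pairs, so
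$$\sum_iy_{ij}=1,\qquad y_{ij}\le\frac{160}{n}\le\frac1{16N},\qquad\sum_{i,j}y_{ij}\hat e_{ij}\ge\Gamma.\tag{5}$$

*Sampling it.* If $i$ bids on $j$, independently *mark* the bid with probability
$$(1-\lambda)\frac{y_{ij}}{\pi_{ij}b_{ij}}.$$
This is at most $1$ by (1) and (5). The expected marked amount of agent $i$ in cell $j$ is $(1-\lambda)y_{ij}$, and different agents behave independently.

Let $W$ be the sum of $b_{ij}\hat e_{ij}$ over the marked bids, and let $\mu=\mathbb EW$. By (5), $\mu\ge(1-\lambda)\Gamma$. Each agent contributes between $0$ and $\eta\Gamma$ to $W$, so $\operatorname{Var}W\le\eta\Gamma\mu\le2\eta\mu^2$. Hence
$$\Pr[W<(1-\lambda)\mu]\le2\eta/\lambda^2.\tag{6}$$

Call a cell *overloaded* if its marked amounts sum to more than $1-3\eta$. Let $W'$ be the part of $W$ that comes from overloaded cells.

Condition on agent $i$ having a marked bid on cell $j$. The total marked amount of the other agents in this cell has mean at most $1-\lambda$ and variance at most $\eta$. It must exceed $1-4\eta$ for the cell to be overloaded. By Chebyshev's inequality, this has probability at most $\eta/(\lambda-4\eta)^2\le4\eta/\lambda^2$. Therefore $\mathbb EW'\le4\eta\mu/\lambda^2$, and
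$$\Pr[W'>\lambda\mu]\le4\eta/\lambda^3.\tag{7}$$
The bounds in (6) and (7) sum to less than $0.1$. Outside these two events, $W-W'\ge(1-2\lambda)\mu$.

*Comparison with the accepted bids.* In each cell, Step 3 either accepts every bid with $e_{ij}>0$, or accepts a total amount of at least $1-3\eta$ in decreasing order of $e_{ij}$. Its sum of $b_{ij}e_{ij}$ is thus at least that of any set of bids on this cell with total amount at most $1-3\eta$. Apply this to the marked bids in each cell that is not overloaded. We obtain
$$(1-\eta)\sum_{\text{accepted}}b_{ij}e_{ij}\ \ge\ (1-\eta)(1-2\lambda)(1-\lambda)\Gamma\ \ge\ (1-4\lambda)\Gamma=\Delta.\qquad∎$$

Claims 9–12 exclude five bad events, each of probability at most $0.1$. If none of them occurs, conditions 1 and 3 of the test hold, and (2) gives condition 2. So an attempt succeeds with probability at least $1/2$.

### 3.4 Completing the proof of Lemma 7

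Repeat independent attempts until one succeeds. Let $U$ consist of its accepted bidders and recruits. Divide each cell according to the fractions $f_i$, using Lemma 6 with $\delta=\delta_j/6$. By condition 3, the total size and the expected number of queries are $O(K)$. By Claim 8, every agent has
$$v_i(X_i)\succeq c_i/N,\tag{8}$$
and the number of partial agents is at most $(2/\eta+6)K\le N/160$.

It may happen that $|c|<N/2$, but only for chores. In that case, add agents to $U$ one at a time, as full agents with empty pieces, until $|c|\ge N/2$. Agents are available because $|U|<N/2+N/160<n$ as long as $|c|<N/2$. These additions preserve (8), and they end with $|c|\le N/2+2\le N$.

In all cases $|c|\succeq N$, so $c_i/N\succeq c_i/|c|$. By (8), the allocation is $c$-fair. Also $|U|\ge|c|/2\ge N/4=\Omega(n)$, so at most $|U|/40$ agents are partial. ∎

## 4. Proof of Theorem 1

We show that for any weights $w_i\in[1,2]$, a $w$-fair allocation of size $O(n)$ can be found with $O(n)$ expected queries. If $n<80n_0$, use Lemma 6. Otherwise put $k=\lfloor n/80\rfloor$ and proceed as follows.

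**Serve most agents.** Start with a pool containing all agents. While the pool has at least $2k$ agents, apply Lemma 7 to any $k$ of them, and remove the resulting set $U$ from the pool.

There are at most $n/(\beta k)=O(1)$ rounds. Each gives an allocation of $[0,1]$ of size $O(n)$, whose credits sum to $\Theta(n)$. Let $c$ be the sum of the credit vectors. A constant number of applications of Lemma 5 gives a $c$-fair allocation of size at most $Cn$, for an absolute constant $C$. All of this takes $O(n)$ expected queries.

**Recurse.** The final pool has between $k$ and $2k\le n/40$ agents. The sets $U$ are disjoint, so at most $n/40$ agents were partial. The vector $r=w-c$ therefore has at most $n/20$ nonzero entries, all in $[1/2,2]$, and $|r|\ge k$.

Double these entries, and split each agent whose new weight exceeds $2$ into two equal clones. This gives an instance with at most $n/10$ agents and weights in $[1,2]$. Solve it recursively on the whole interval $[0,1]$ to obtain an $r$-fair allocation.

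**Mix.** Apply Lemma 5 to the $c$-fair and $r$-fair allocations. Since $c+r=w$, the result is $w$-fair.

Let $S(n)$ and $Q(n)$ be the worst-case size and the worst-case expected number of queries, over instances with at most $n$ agents. Then
$$S(n)\le5\,S(\lfloor n/10\rfloor)+5Cn+O(1),$$
so $S(n)=O(n)$. Both $|c|$ and $|r|$ are $\Theta(n)$, so the last mixing step takes $O(n)$ expected queries. Hence
$$Q(n)\le Q(\lfloor n/10\rfloor)+O(n),$$
and $Q(n)=O(n)$.

Equal weights give a proportional allocation. For general entitlements, let $t_{\min}=\min_it_i$ and split agent $i$ into $\lfloor t_i/t_{\min}\rfloor$ equal clones. There are at most $1/t_{\min}$ clones, and their weights lie in $[1,2]$ after division by $t_{\min}$. ∎

## 5. Proof of Theorem 2

### A family of distortions

For $\gamma\ge0$, define an increasing bijection of $[0,1]$ by
$$\varphi_\gamma(s)=s(2s)^\gamma\quad\text{for } s\le\tfrac12,\qquad\varphi_\gamma(s)=1-\varphi_\gamma(1-s)\quad\text{for } s\ge\tfrac12.$$
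It satisfies
$$\varphi_\gamma(s)/s\le(4s)^\gamma\qquad(0<s<1).\tag{9}$$
This is clear for $s\le1/2$. For $s=1-r\ge1/2$,
$$\frac{\varphi_\gamma(s)}s=1+\frac{r\,(1-(2r)^\gamma)}{s}\le1+2r\gamma\ln\frac1{2r}\le1+\frac\gamma e\le2^\gamma\le(4s)^\gamma.$$

### The adversary

Let $F_i(x)=v_i([0,x])$. A *probe* specifies one coordinate of a point $(x,F_i(x))$ and learns the other. Our valuations will have positive densities, so every query can be answered with at most two probes.

The points known for an agent divide $[0,1]$ into *gaps*, each with a known positive length and value. Initially there is one gap, with length and value $1$. Set
$$T=\frac{\ln m}{\ln4},\qquad\gamma_t=\frac{(\ln(T/t))^+}{\ln m}\quad(t=1,2,\dots).$$
The sequence $\gamma_t$ is nonincreasing, and
$$\sum_t\gamma_t\le\frac1{\ln m}\int_0^T\ln(T/x)\,dx=\frac{T}{\ln m}=\frac1{\ln4}.$$

A probe at a known point receives the known answer. Suppose the $t$-th probe to an agent falls inside a gap of value $u$ and length $\ell$. The adversary splits this gap into two, with
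$$\text{values }\ su,\ (1-s)u\qquad\text{and lengths }\ \varphi_{\gamma_t}(s)\,\ell,\ \varphi_{\gamma_t}(1-s)\,\ell.$$
Since $\varphi_{\gamma_t}$ is a bijection, either kind of probe determines a unique $s\in(0,1)$.

Suppose the protocol ends after $k_i$ probes to agent $i$. Consider a final gap of this agent, with value $u\le1/m$ and length $\ell$. It arose from splits at a nonempty set $P$ of times, with value fractions $s_t$ whose product is $u$. By (9),
$$\frac\ell u\le\prod_{t\in P}(4s_t)^{\gamma_t}\le4^{\sum_t\gamma_t}\,u^{\gamma_{k_i}}\le e\,m^{-\gamma_{k_i}}\le\frac{e\,k_i}{T}.\tag{10}$$

### The bound

Call a gap of agent $i$ *touched* if it meets $X_i$ in positive length. Every positive density that gives the gaps their recorded values is consistent with all the answers. Such a density can put an arbitrarily large proportion of each touched gap's value inside $X_i$. Since the protocol is correct, the touched gaps have total value at most $1/m$.

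By (10), $X_i$ has length at most $ek_i/(Tm)$. The pieces cover $[0,1]$, so $\sum_ik_i\ge Tm/e$. The number of queries is therefore at least
$$\frac{m\ln m}{2e\ln4}\ge\frac{m\ln m}{8}.$$

For the second assertion, use
$$T=\tfrac15\ln(m/3),\qquad \gamma_t=\frac{(\ln(T/t))^+}{\ln(m/3)}.$$
Now $4^{\sum_t\gamma_t}\le4^{1/5}<4/3$. The calculation in (10) gives $\ell/u\le4/3$ for every gap, and $\ell/u\le4k_i/(3T)$ whenever $u\le3/m$.

Put density $1/2$ everywhere. Each gap then has remaining mass $u-\ell/2\ge u/3$. Place this mass uniformly on the gap's intersection with $X_i$ if the gap is touched, and uniformly on the gap otherwise. Correctness forces the touched gaps to have total value at most $3/m$. So $X_i$ has length at most $4k_i/(Tm)$, and the protocol makes at least $Tm/8=\frac1{40}m\ln(m/3)$ queries. ∎

## 6. Proof of Corollary 3

For the upper bounds, divide the chore proportionally among any $\lceil m\rceil$ of the agents. The Even–Paz protocol for chores [7, 8] does this deterministically with $O(m\log m)$ queries, and Theorem 1 does it with $O(m)$ expected queries. Theorem 2 gives the deterministic lower bound.

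For the Las Vegas lower bound, run a chore protocol with all valuations uniform. At least $m$ agents receive pieces of positive length. Suppose that, with positive probability, one of them is never queried. By countability, there are a fixed agent $i$ and a fixed interval $J$ with distinct rational endpoints such that, with positive probability, $i$ is not queried and $J\subseteq X_i$. Replace $v_i$ by the uniform measure on $J$. These executions are unchanged, and they now give $i$ a cost of $1>1/m$. This is a contradiction, so the protocol almost surely makes at least $m$ queries.

For cake with $n\ge2$, the same argument with $J$ disjoint from $X_i$ shows that every agent must be queried. Theorem 1 gives the matching upper bound. ∎

## References

1. S. Arndt, S. Im, B. Moseley and K. Pruhs. No, cake cutting really is a piece of cake. arXiv:2606.07238, 2026.
2. S. Arndt, K. Pruhs and T. Tran. An $\Omega(n\log n)$ randomized lower bound for cutting a cake into proportionally fair pieces. arXiv:2605.21829, 2026.
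3. F. Brandl and A. Mackenzie. Dividing a cake for the irrationally entitled. arXiv:2508.09004, 2025.
4. Á. Cseh and T. Fleiner. The complexity of cake cutting with unequal shares. *ACM Transactions on Algorithms*, 2020. arXiv:1709.03152.
5. J. Edmonds and K. Pruhs. Cake cutting really is not a piece of cake. *SODA* 2006; *ACM Transactions on Algorithms*, 2011.
6. J. Edmonds and K. Pruhs. Balanced allocations of cake. *FOCS* 2006.
7. S. Even and A. Paz. A note on cake cutting. *Discrete Applied Mathematics* 7(3):285–296, 1984.
8. A. Farhadi and M. Hajiaghayi. On the complexity of chore division. *IJCAI* 2018. arXiv:1710.00271.
9. A. Farhadi and M. Hajiaghayi. The query complexity of envy-free division: cake, chores, and mixed resources. arXiv:2611.11424, 2026.
10. S. Mackenzie and M. Suzuki. Exact envy-free cake cutting with polynomial expected queries. arXiv:2610.28535, 2026.
11. H. Steinhaus. The problem of fair division. *Econometrica* 16:101–104, 1948.
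12. J. Robertson and W. Webb. *Cake-Cutting Algorithms: Be Fair If You Can.* A K Peters, 1998.
13. G. J. Woeginger and J. Sgall. On the complexity of cake cutting. *Discrete Optimization* 4(2):213–220, 2007.
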